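\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsfonts}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{claim}{Claim}
\newtheorem{cor}{Corollary}
\newtheorem{rem}{Remark}

\begin{document}

\title[]{On the rationality of the moduli spaces of hypersurfaces of even degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the moduli space of hypersurfaces of degree $d$ in $\mathbb P^{n-1}$ is rational for every even $d\geq 12$ and every $n\geq 4$ prime to $d$, with at most four exceptions. No inequality between the degree and the dimension is required. The proof uses a quadratic concomitant which is a sum of squares of bracket monomials, and it needs no machine computation.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

The question whether the absolute invariants of a form generate a purely transcendental field goes back to the invariant theory of the 19th century. For quaternary cubics the positive answer follows from the work of Clebsch and Salmon. For binary forms it was obtained by Bogomolov and Katsylo (see \cite{K1}, \cite{BK}). Ternary forms were studied by Shepherd-Barron \cite{SB}, Katsylo (\cite{K2}, \cite{K3}), and B\"ohning and Graf von Bothmer \cite{BB}. A survey of the problem is given in \cite{D}.

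Let $E\simeq\mathbb C^n$ be the space of linear forms in $n$ variables and $V=S^dE$ the space of forms of degree $d$. The group $\Gamma=GL(E)/\mu_d$ acts faithfully on $V$; here $\mu_d$ is the group of scalar operators $c$ with $c^d=1$. By the {\it moduli space $\mathcal M_{d,n}$ of hypersurfaces of degree $d$ in $\mathbb P^{n-1}$} we mean any variety whose function field is
$$\mathbb C(V)^{\Gamma}=\mathbb C(\mathbb P(V))^{PGL(E)}.$$
The results on plane curves were extended and summarized in \cite{BBK} as follows.

\begin{thm}\label{known}
The variety $\mathcal M_{d,3}$ is rational if $d$ is different from $6$, $7$, $8$, $11$, $12$, $14$, $15$, $16$, $18$, $20$, $23$, $24$, $26$, $32$, and $48$.
\end{thm}

Two problems in higher dimensions are raised in the introduction of \cite{BB}. The first is to obtain rationality results valid for all $n$, even when $d$ is allowed to be large compared with $n$. The second concerns degrees which are small compared with $n$, and for these the authors of \cite{BB} do not venture a conjecture. I know of no published proof of the rationality of $\mathcal M_{d,n}$ for any $d\geq 3$ and $n\geq 5$.

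This paper solves both problems for even $d\geq 12$ prime to $n$, apart from four pairs. The main result (Theorem \ref{main}) is that {\it $\mathcal M_{d,n}$ is rational if $d\geq 12$ is even, $n\geq 4$ is prime to $d$, and $(d,n)$ is not one of the pairs}
\begin{equation}\label{exc}
(12,5),\quad (14,5),\quad (16,5),\quad (14,9).
\end{equation}

The proof is a variant of the method of covariants, introduced in \cite{SB} and developed in \cite{BB}. From these papers we take the use of covariants which are linear along the space of forms divisible by a high power of a linear form, and the evaluation of covariants on sums of powers. The difficult step in \cite{BB} and \cite{BBK} is to check, by computer, that a certain linear map is surjective. Here this check is not needed: it is enough to know that the covariants are non-degenerate, and this follows from positivity over $\mathbb R$. Sums of squares were used earlier to prove the non-vanishing of covariants by B\"urgisser, Christandl, and Ikenmeyer \cite{BCI}.

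In \S 1 we prove a criterion of rationality in terms of equivariant fibrations of $V$ into affine subspaces. In \S 2 we associate with a general form a non-degenerate quadric, and in \S 3 an orthogonal frame and a linear form. In \S 4 these data are used to construct the required fibration and to prove Theorem \ref{main}.

\section{Fibrations into affine subspaces}

\subsection{The numerical assumptions.}\label{num}
Below, $d=2e\geq 12$, the number $n\geq 4$ is prime to $d$, and $(d,n)$ is not in the list (\ref{exc}). In particular, $n$ is odd and $n\geq 5$. Put
$$\delta=3\ \text{ if } n\geq 11,\qquad \delta=4\ \text{ if } n=5,7,9.$$
For a non-zero $x\in E$ denote
$$L(x)=x^{d-\delta}\cdot S^{\delta}E\subset V,\qquad l=\dim L(x)=\binom{n+\delta-1}{\delta}.$$
We have
\begin{equation}\label{ineq}
l\geq 2n^2+n-2.
\end{equation}
Indeed, for $\delta=3$ this is the inequality $n^3-9n^2-4n+12\geq 0$, which holds for $n\geq 11$. For $n=5,7,9$ it reads $70\geq 53$, $210\geq 103$, and $495\geq 169$.

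\subsection{A criterion of rationality.}
An algebraic group is called {\it special} if all its principal bundles are locally trivial in the Zariski topology. The groups $SL_n$ and $\mathbb C^*$ are special, and an extension of special groups is special \cite{Se}. If a special group $G$ acts on an irreducible complex variety $Z$ and the stabilizer of a general point is trivial, then a dense invariant open subset of $Z$ is equivariantly isomorphic to $G\times Z_0$, where $G$ acts trivially on $Z_0$ (see \cite{PV}, \S 2).

Since $d$ is prime to $n$, the group $SL(E)$ embeds in $\Gamma$, and the quotient is isomorphic to $\mathbb C^*$. Hence $\Gamma$ is special. Being a connected linear algebraic group over $\mathbb C$, it is a rational variety, and $\dim\Gamma=n^2$.

The following proposition is close to the no-name method (see \cite{BK}, \cite{D}). Its point is that the base of the fibration need not be described.

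\begin{prop}\label{crit}
Let $U\subset V$ be a dense $\Gamma$-invariant open subset and $\pi:U\to Z$ a dominant equivariant morphism to a $\Gamma$-variety. Assume that
\begin{itemize}
\item[$(i)$] for each $f\in U$ we have $\pi^{-1}(\pi(f))=U\cap(f+K_f)$, where $K_f\subset V$ is a linear subspace of dimension at least $n^2$;
\item[$(ii)$] the stabilizer in $\Gamma$ of a general point of $Z$ is trivial.
\end{itemize}
Then $\mathcal M_{d,n}$ is rational.
\end{prop}

\proof We may replace $Z$ by any dense invariant open subset and $U$ by its preimage. So, by $(ii)$, we can assume that $Z=\Gamma\times Z_0$ and that $\pi$ is surjective.

Put $p=\dim V-\dim Z$. By $(i)$ we have $p\geq n^2$. Let $W\subset Z\times V$ be the closure of the graph of $\pi$. A general fibre of $W\to Z$ is reduced and is the closure of the corresponding fibre of $\pi$, so it is a $p$-dimensional affine subspace of $V$. Hence the generic fibre of $W\to Z$ is given by linear equations over $\mathbb C(Z)$, and $W$ is an affine subbundle of $Z\times V$ over a dense open subset of $Z$. Since $W$ is invariant, this subset can be taken invariant, and we can assume that it is $Z$. Then $\pi^{-1}(\{1\}\times Z_0)$ is a non-empty open subset of an affine bundle of rank $p$ over $Z_0$, and $U\simeq\Gamma\times\pi^{-1}(\{1\}\times Z_0)$. Therefore we have birational equivalences
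$$\mathcal M_{d,n}\sim Z_0\times\mathbb C^{p}\sim Z_0\times\Gamma\times\mathbb C^{p-n^2}=Z\times\mathbb C^{p-n^2}.$$

It remains to show that $Z$ is rational. Choose $f\in U$ and an affine subspace $S\subset V$ of codimension $p$ passing through $f$ and transversal to $f+K_f$. The fibres of $W$ over a Zariski neighbourhood of $\pi(f)$ are transversal to $S$, so each of them meets $S$ in one point. Thus $\pi$ is injective on a neighbourhood of $f$ in $S$. Since $\dim S=\dim Z$, the map $\pi|_S$ is birational. \qed

\subsection{On the forms having automorphisms.}
Denote by $\Sigma\subset V$ the set of forms fixed by some non-scalar element of finite order of $GL(E)$. The next lemma will be used to check condition $(ii)$.

\begin{lem}\label{aut}
The union of the sets $\Sigma+L(x)$, $x\in E\setminus\{0\}$, is not Zariski dense in $V$.
\end{lem}

\proof Let $g$ be a non-scalar element of finite order. Choose a basis $x_1,\dots,x_n$ of eigenvectors of $g$ such that $x_1$ and $x_2$ have different eigenvalues. The space $V^g$ is spanned by monomials. Let $\mu$ be a monomial in $x_3,\dots,x_n$ of degree $d-s$, where $1\leq s\leq d$. At least one of the monomials $x_1^s\mu$ and $x_1^{s-1}x_2\mu$ is not fixed by $g$. The number of such $\mu$ is $c=\binom{n+d-3}{n-2}$, so $V^g$ has codimension at least $c$.

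Consequently $\Sigma$ lies in the union of the $GL(E)$-translates of finitely many subspaces of codimension at least $c$. By (\ref{ineq}), the closure of the union in the lemma has dimension at most
$$\dim V-c+n^2+(n-1)+l\leq \dim V-c+2l.$$
Finally,
$$c\geq\binom{n+7}{9}>2\binom{n+3}{4}\geq 2l.$$
Indeed, the middle inequality is $220>140$ for $n=5$, and when $n$ increases by one, its two sides are multiplied by $\frac{n+8}{n-1}$ and $\frac{n+4}{n}$, respectively. \qed

\section{The quadric associated with a form}

\subsection{Admissible maps.}
Let $T$ be a vector space, $k\geq 2$, and let $F:E^k\to T$ be a symmetric polynomial map, homogeneous of degree $d$ in each argument. There is a unique symmetric $k$-linear map $\widetilde F:V^k\to T$ such that
$$\widetilde F(\ell_1^d,\dots,\ell_k^d)=F(\ell_1,\dots,\ell_k).$$
Put $\Phi_F(f)=\frac{1}{k!}\widetilde F(f,\dots,f)$. This is the classical symbolic notation \cite{GY}.

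We call $F$ {\it admissible} if, for all $x,y,y',\ell_3,\dots,\ell_k\in E$, the polynomial
\begin{equation}\label{adm}
F(x+sy,\,x+s'y',\,\ell_3,\dots,\ell_k)
\end{equation}
in $s$ and $s'$ has no terms of total degree $\leq 2\delta$.

\begin{claim}\label{lin}
Let $F$ be admissible. Then
\begin{itemize}
\item[$(i)$] for all $f\in V$ and $x\in E\setminus\{0\}$, the map $v\mapsto\Phi_F(f+v)-\Phi_F(f)$ is linear on $L(x)$, and $\Phi_F$ vanishes on $L(x)$;
\item[$(ii)$] for all $t_i\in\mathbb C$ and $\ell_i\in E$ we have
$$\Phi_F\Big(\sum_i t_i\ell_i^d\Big)=\sum_{i_1<\dots<i_k}t_{i_1}\cdots t_{i_k}F(\ell_{i_1},\dots,\ell_{i_k}).$$
\end{itemize}
\end{claim}

\proof The coefficient of $s^i(s')^j$ in (\ref{adm}) is
$$\binom di\binom dj\widetilde F\big(x^{d-i}y^i,\,x^{d-j}(y')^j,\,\ell_3^d,\dots,\ell_k^d\big),$$
and it vanishes for $i,j\leq\delta$. The forms $x^{d-i}y^i$ with $i\leq\delta$ span $L(x)$, and the $d$-th powers span $V$. So $\widetilde F$ vanishes whenever two of its arguments lie in $L(x)$, which gives $(i)$. Assertion $(ii)$ follows from multilinearity, since $F$ vanishes when two of its arguments coincide. \qed

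\subsection{Systems of brackets.}
Fix a volume form on $E$. Its value $[y_1,\dots,y_n]$ is called the {\it bracket} of the vectors $y_1,\dots,y_n$. A product of brackets will be described by a sequence of subsets $B_1,\dots,B_b$ of $\{1,\dots,k\}$, not necessarily distinct. We call such a sequence
\begin{itemize}
\item a {\it system of the first kind} if $|B_1|=n-1$, $|B_2|=\dots=|B_b|=n$, and each index belongs to exactly $e$ of the sets;
\item a {\it system of the second kind} if $|B_1|=\dots=|B_b|=n$, each index $i<k$ belongs to exactly $e$ of the sets, and the index $k$ belongs to exactly $e-1$ of them.
\end{itemize}
The {\it overlap} of a system is the minimum, over all pairs $i\neq j$, of the number of $\alpha$ such that $i,j\in B_\alpha$.

\begin{claim}\label{deal}
Let $1\leq r\leq e-1$.
\begin{itemize}
\item[$(i)$] If $m=(rn-1)/e$ is an integer, then there is a system of the first kind with $k=n+m$ and overlap at least $e-r$.
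\item[$(ii)$] If $m=(rn+1)/e$ is an integer, then there is a system of the second kind with $k=n+m$ and overlap at least $e-r-1$. If, in addition, $(r+1)(m-1)\geq k-1$, then the overlap is at least $e-r$.
\end{itemize}
\end{claim}

\proof In both cases $m\geq 1$. Put $b=e+r$. We construct the sets $O_i=\{\alpha\mid i\notin B_\alpha\}\subset\{1,\dots,b\}$. The number of $\alpha$ such that $i,j\in B_\alpha$ is then $b-|O_i\cup O_j|$.

$(i)$ Write the numbers $1,\dots,b$ in increasing order, repeating the number $1$ exactly $m+1$ times and each of the others $m$ times. This list has length $bm+1=rk$. Let $O_i$ consist of the terms whose positions are congruent to $i$ modulo $k$. Equal terms occupy at most $m+1\leq k$ consecutive positions, so they fall into different sets $O_i$. Hence $|O_i|=r$, $|B_1|=k-m-1=n-1$, and $|B_\alpha|=k-m=n$ for $\alpha>1$. The overlap is at least $b-2r=e-r$.

$(ii)$ Put $O_k=\{1,\dots,r+1\}$. Write the numbers $1,\dots,b$ in increasing order, repeating each element of $O_k$ exactly $m-1$ times and each of the other numbers $m$ times. This list has length $bm-r-1=r(k-1)$. For $i<k$, let $O_i$ consist of the terms whose positions are congruent to $i$ modulo $k-1$. Since $m\leq k-1$, we obtain as above that $|O_i|=r$ for $i<k$ and $|B_\alpha|=n$ for all $\alpha$. The overlap is at least $b-2r-1=e-r-1$. If $(r+1)(m-1)\geq k-1$, then the first $k-1$ terms of the list lie in $O_k$. In this case every $O_i$ meets $O_k$, and so $|O_i\cup O_j|\leq 2r$ for all $i\neq j$. \qed

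\begin{lem}\label{system}
There is a system of the first or of the second kind with $k>n$ and overlap at least $\delta+1$.
\end{lem}

\proof Define $r_0$ by the conditions $r_0n\equiv 1\pmod e$ and $1\leq r_0\leq e-1$. If $r_0\leq e-\delta-1$, apply Claim \ref{deal}$(i)$ with $r=r_0$. If $r_0\geq\delta+2$, apply Claim \ref{deal}$(ii)$ with $r=e-r_0$. It remains to consider the case
\begin{equation}\label{rest}
e-\delta\leq r_0\leq\delta+1.
\end{equation}

Let $\delta=3$. Since $e\geq 6$ and $r_0$ is prime to $e$, it follows from (\ref{rest}) that $e=7$ and $r_0=4$. Apply Claim \ref{deal}$(ii)$ with $r=3$ and $m=(3n+1)/7$. The inequality $4(m-1)\geq n+m-1$ is equivalent to $n\geq 9$, so the overlap is at least $4$.

Let $\delta=4$. Then $n\in\{5,7,9\}$ and, by (\ref{rest}), $e\leq 9$. The possibilities are listed in the table
$$\begin{array}{c|ccccccccc}
e&6&6&7&7&8&8&8&9&9\\
n&5&7&5&9&5&7&9&5&7\\ \hline
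r_0&5&1&3&4&5&7&1&2&4
\end{array}$$
and (\ref{rest}) holds only for $(e,n)=(6,5)$, $(7,5)$, $(7,9)$, and $(8,5)$. These are the excluded pairs (\ref{exc}). \qed

\subsection{Construction of the quadric.}\label{quadric}
Fix a system $B_1,\dots,B_b\subset\{1,\dots,k\}$ given by Lemma \ref{system}. For a subset $B\subset\{1,\dots,k\}$ denote by $\ell_B$ the tuple of the vectors $\ell_i$, $i\in B$. Their order is irrelevant, since all brackets will be squared. If the system is of the first kind, define $F:E^k\to S^2E^*$ by
$$F(\ell_1,\dots,\ell_k)(y)=\sum_{\sigma\in\mathbb S_k}[y,\ell_{\sigma(B_1)}]^2\prod_{\alpha=2}^{b}[\ell_{\sigma(B_\alpha)}]^2,\qquad y\in E.$$
If it is of the second kind, define $F:E^k\to S^2E$ by
$$F(\ell_1,\dots,\ell_k)=\sum_{\sigma\in\mathbb S_k}\ell_{\sigma(k)}^2\prod_{\alpha=1}^{b}[\ell_{\sigma(B_\alpha)}]^2.$$
In both cases $F$ is symmetric and has degree $2e=d$ in each argument. Put $Q=\Phi_F$. For $g\in GL(E)$ we have $Q(gf)=(\det g)^{2b}\,g\,Q(f)$.

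If $Q(f)$ is non-degenerate, it defines a non-degenerate symmetric bilinear form $q_f$ on $E$. Namely, $q_f=Q(f)$ for a system of the first kind, and $q_f$ is the form dual to $Q(f)$ for a system of the second kind. Its class $[q_f]\in\mathbb P(S^2E^*)$ depends equivariantly on $f$.

Fix a real form $E_{\mathbb R}$ of $E$ on which the bracket is real.

\begin{prop}\label{pos}
The map $F$ is admissible. Moreover, there are vectors $\ell_1,\dots,\ell_k\in E_{\mathbb R}$ and a positive definite symmetric bilinear form $q$ on $E_{\mathbb R}$ such that
\begin{itemize}
\item[$(i)$] any $n$ of the vectors $\ell_i$ are linearly independent;
\item[$(ii)$] if $f=\sum_{i=1}^kt_i\ell_i^d$ with all $t_i\neq 0$, then $Q(f)$ is non-degenerate and $[q_f]=[q]$;
\item[$(iii)$] $q(\ell_i,\ell_j)\neq 0$ for all $i$ and $j$.
\end{itemize}
\end{prop}

\proof In each summand of $F$, at least $\delta+1$ of the squared brackets contain both $\ell_1$ and $\ell_2$. After the substitution $\ell_1=x+sy$, $\ell_2=x+s'y'$, such a bracket vanishes at $s=s'=0$. Hence the polynomial (\ref{adm}) has no terms of degree less than $2\delta+2$, and $F$ is admissible.

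Let real vectors $\ell_1,\dots,\ell_k$ satisfy $(i)$. Then all the products of squared brackets in the definition of $F$ are positive. For a system of the first kind, $F(\ell_1,\dots,\ell_k)$ is therefore a linear combination with positive coefficients of the squares of all linear functions $y\mapsto[y,\ell_B]$, $|B|=n-1$, and these functions span $E^*$. For a system of the second kind, it is a linear combination with positive coefficients of $\ell_1^2,\dots,\ell_k^2$. In both cases it is positive definite. Let $q$ be the corresponding form on $E$, that is, $F(\ell_1,\dots,\ell_k)$ itself or its dual. By Claim \ref{lin}$(ii)$ we have $Q(f)=t_1\cdots t_kF(\ell_1,\dots,\ell_k)$, which gives $(ii)$.

The numbers $q(\ell_i,\ell_j)$, $i\neq j$, are rational functions of $(\ell_1,\dots,\ell_k)$. Since $F$ is symmetric, $\mathbb S_k$ permutes these functions transitively. They cannot all vanish identically, because a Euclidean space of dimension $n$ does not contain $k>n$ pairwise orthogonal non-zero vectors. So none of them vanishes identically, and $(iii)$ holds for a general choice of real vectors $\ell_i$. \qed

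\section{The frame and the linear form associated with a form}

\subsection{The frame.}\label{frame}
Let $q$ be a non-degenerate symmetric bilinear form on $E$. Define a linear map $A_q:V\to\operatorname{End}(E)$ by
$$A_q(\ell^d)(y)=q(\ell,\ell)^{e-1}q(\ell,y)\,\ell.$$
This is possible since the right-hand side is homogeneous of degree $d$ in $\ell$. The operators $A_q(f)$ are self-adjoint with respect to $q$, and $A_{cq}=c^eA_q$.

Denote by $U_0\subset V$ the set of forms $f$ such that $Q(f)$ is non-degenerate and $A_{q_f}(f)$ has $n$ distinct eigenvalues. This set is open and invariant. For $f\in U_0$, the eigenlines of $A_{q_f}(f)$ span $E$ and are pairwise orthogonal with respect to $q_f$; hence they are not isotropic. The unordered set of these lines will be called the {\it frame} of $f$ and denoted by $\varphi_f\in\operatorname{Sym}^n\mathbb P(E)$.

We call a basis $x_1,\dots,x_n$ of $E$ {\it adapted} to $f$ if its vectors lie on the lines of $\varphi_f$ and
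$$q_f(x_1,x_1)=\dots=q_f(x_n,x_n).$$
This notion depends only on $[q_f]$ and $\varphi_f$. An adapted basis exists, and it is unique up to permutations, changes of signs, and multiplication of all its vectors by a common constant.

\subsection{The linear form.}
Let $\overline x=(x_1,\dots,x_n)$ be a basis of $E$. For vectors $\ell_j=\sum_i\ell_{ji}x_i$, $j=1,\dots,n$, put $D_1=\det(\ell_{ji})$, $D_2=\det(\ell_{ji}^2)$, and
\begin{equation}\label{H}
H_{\overline x}(\ell_1,\dots,\ell_n)=D_1^{2\delta+1}D_2\sum_{i=1}^n(\ell_{1i}\ell_{2i}\cdots\ell_{ni})^{d-2\delta-3}\,x_i.
\end{equation}
The exponent $d-2\delta-3$ is positive and odd. The map $H_{\overline x}:E^n\to E$ has degree $d$ in each argument. It is symmetric, since both $D_1^{2\delta+1}$ and $D_2$ are alternating, and it is admissible, since it is divisible by $D_1^{2\delta+1}$. Put $\Lambda_{\overline x}=\Phi_{H_{\overline x}}:V\to E$.

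\begin{claim}\label{welldef}
If two bases are adapted to the same form, then the corresponding maps $\Lambda_{\overline x}$ differ by a non-zero constant factor.
\end{claim}

\proof A permutation of the basis changes neither $D_1^{2\delta+1}D_2$ nor the sum in (\ref{H}). Multiplication of the basis by $c$ multiplies $H_{\overline x}$ by $c^{1-nd}$. Replace $x_i$ by $-x_i$ for one value of $i$. Then all $\ell_{ji}$ with this $i$ change sign, so $D_1$ changes sign and $D_2$ does not. The $i$-th term of the sum is multiplied by $(-1)^{n(d-2\delta-3)+1}=1$, because $n$ is odd, and the other terms do not change. Thus $H_{\overline x}$ changes sign. \qed

\medskip

Denote by $U$ the set of $f\in U_0$ such that $\Lambda_{\overline x}(f)\neq 0$ for a basis $\overline x$ adapted to $f$. For $f\in U$ put $\xi_f=[\Lambda_{\overline x}(f)]\in\mathbb P(E)$. The adapted bases which are orthonormal with respect to $q_f$ form a finite unramified covering of $U_0$, and $\Lambda_{\overline x}(f)$ is regular on this covering. It follows from Claim \ref{welldef} that $U$ is open and that $f\mapsto\xi_f$ is a morphism on $U$. If $\overline x$ is adapted to $f$ and $g\in GL(E)$, then $g\overline x$ is adapted to $gf$ and $\Lambda_{g\overline x}(gf)=g\Lambda_{\overline x}(f)$. Hence $U$ is invariant, and $[q_f]$, $\varphi_f$, and $\xi_f$ depend equivariantly on $f$.

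\begin{prop}\label{nonempty}
The set $U$ is not empty.
\end{prop}

\proof Take $\ell_1,\dots,\ell_k$ and $q$ as in Proposition \ref{pos}. For a small $\tau>0$ put
$$f_\tau=\sum_{i=1}^kt_i\ell_i^d,\qquad t_i=\tau^i\,q(\ell_i,\ell_i)^{1-e}.$$
Then $Q(f_\tau)$ is non-degenerate and $[q_{f_\tau}]=[q]$. The operator $A_\tau=A_q(f_\tau)$ is given by
$$A_\tau(y)=\sum_{i=1}^k\tau^i\,q(\ell_i,y)\,\ell_i.$$
It is self-adjoint and positive definite on the Euclidean space $(E_{\mathbb R},q)$. Let $\lambda_1\geq\dots\geq\lambda_n>0$ be its eigenvalues.

Let $1\leq s\leq n$. For $I=\{i_1<\dots<i_s\}$ put $w_I=\ell_{i_1}\wedge\dots\wedge\ell_{i_s}$. By the Cauchy--Binet formula,
$$(\wedge^sA_\tau)(w)=\sum_{I}\tau^{i_1+\dots+i_s}\,q(w_I,w)\,w_I,$$
where $q$ also denotes the induced scalar product on $\wedge^sE_{\mathbb R}$. So, as $\tau\to 0$, the operator $\tau^{-s(s+1)/2}\wedge^sA_\tau$ tends to a positive multiple of the orthogonal projection onto the line spanned by $\ell_1\wedge\dots\wedge\ell_s$. Its largest eigenvalue $\tau^{-s(s+1)/2}\lambda_1\cdots\lambda_s$ therefore has a finite positive limit. As this holds for all $s$, each $\tau^{-s}\lambda_s$ has a finite positive limit. Hence the $\lambda_s$ are distinct and $f_\tau\in U_0$ for small $\tau$.

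The same convergence shows that the sum of the eigenlines corresponding to $\lambda_1,\dots,\lambda_s$ tends to the span of $\ell_1,\dots,\ell_s$. Thus we can choose $q$-orthonormal eigenbases $\overline x(\tau)$ of $A_\tau$ which tend to the basis $\overline x(0)$ obtained from $\ell_1,\dots,\ell_n$ by the Gram--Schmidt process. The basis $\overline x(\tau)$ is adapted to $f_\tau$. By Claim \ref{lin}$(ii)$,
$$\lim_{\tau\to 0}\frac{\Lambda_{\overline x(\tau)}(f_\tau)}{t_1\cdots t_n}=H_{\overline x(0)}(\ell_1,\dots,\ell_n),$$
since every other product of $n$ of the numbers $t_i$ with distinct indices has higher order in $\tau$.

In the basis $\overline x(0)$, the matrices $(\ell_{ji})$ and $(\ell_{ji}^2)$ are triangular with non-zero diagonal entries, so $D_1D_2\neq 0$. Moreover,
$$\ell_{j1}=q(\ell_j,\ell_1)\,q(\ell_1,\ell_1)^{-1/2}\neq 0$$
for all $j$ by Proposition \ref{pos}$(iii)$. So the coefficient of $x_1$ in (\ref{H}) is not zero. Therefore the limit above is not zero, and $f_\tau\in U$ for small $\tau$. \qed

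\section{Rationality of the moduli spaces}

\subsection{Construction of the fibration.}
The space $L(x)$ depends only on the point $\xi=[x]\in\mathbb P(E)$, and we also denote it by $L(\xi)$. Let $\mathcal V$ be the total space of the $\Gamma$-equivariant vector bundle over
$$\mathbb P(S^2E^*)\times\operatorname{Sym}^n\mathbb P(E)\times\mathbb P(E)$$
whose fibre at $([q],\varphi,\xi)$ is $V/L(\xi)$. Consider the equivariant morphism
$$\pi:U\to\mathcal V,\qquad \pi(f)=\big([q_f],\ \varphi_f,\ \xi_f,\ f\bmod L(\xi_f)\big),$$
and denote by $Z$ the closure of its image.

\begin{claim}\label{fibres}
For each $f\in U$ we have $\pi^{-1}(\pi(f))=U\cap(f+K_f)$, where $K_f$ is a linear subspace of $L(\xi_f)$ and $\dim K_f\geq n^2$.
\end{claim}

\proof Put $q=q_f$ and fix a basis $\overline x$ adapted to $f$. Let $K_f$ be the set of $v\in L(\xi_f)$ satisfying the following conditions:
\begin{itemize}
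\item[$(a)$] $Q(f+v)-Q(f)\in\mathbb C\,Q(f)$;
\item[$(b)$] the operator $A_q(v)$ is diagonal in the basis $\overline x$;
\item[$(c)$] $\Lambda_{\overline x}(f+v)-\Lambda_{\overline x}(f)\in\mathbb C\,\Lambda_{\overline x}(f)$.
\end{itemize}
Here $q$ and $\overline x$ do not depend on $v$. By Claim \ref{lin}$(i)$, conditions $(a)$ and $(c)$ consist of $\frac{n(n+1)}2-1$ and $n-1$ homogeneous linear equations in $v$, respectively. The matrix of $A_q(v)$ in the basis $\overline x$ is symmetric, so $(b)$ consists of $\frac{n(n-1)}2$ such equations. In total there are $n^2+n-2$ equations, which need not be independent. By (\ref{ineq}),
$$\dim K_f\geq l-(n^2+n-2)\geq n^2.$$

If $\pi(f')=\pi(f)$, then $f'-f\in L(\xi_f)$. So let $f'=f+v\in U$ with $v\in L(\xi_f)$. Since $Q(f')\neq 0$, the equality $[q_{f'}]=[q_f]$ is equivalent to $(a)$. Assume that it holds. Then $A_{q_{f'}}(f')$ is a non-zero multiple of $A_q(f)+A_q(v)$ and has distinct eigenvalues, so the equality $\varphi_{f'}=\varphi_f$ is equivalent to $(b)$. If this also holds, then $\overline x$ is adapted to $f'$ and $\Lambda_{\overline x}(f')\neq 0$, so the equality $\xi_{f'}=\xi_f$ is equivalent to $(c)$. When all three equalities hold, the last components of $\pi(f')$ and $\pi(f)$ coincide as well. \qed

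\begin{claim}\label{free}
The stabilizer in $\Gamma$ of a general point of $Z$ is trivial.
\end{claim}

\proof By Proposition \ref{nonempty} and Lemma \ref{aut}, it is enough to consider the points $\pi(f)$, where $f\in U$ lies in none of the sets $\Sigma+L(x)$. Let $g\in GL(E)$ fix $\pi(f)$. Then $g$ preserves $[q_f]$ and $\varphi_f$, so it takes a basis adapted to $f$ to another such basis. By subsection \ref{frame}, some positive power $g^N$ is a scalar operator $c$.

Since $Q(f)\neq 0$, Claim \ref{lin}$(i)$ shows that the class of $f$ in $V/L(\xi_f)$ is not zero. This class is fixed by $g$. Hence $c^d=1$, and $g$ has finite order. The barycentre of the orbit of $f$ under the powers of $g$ is fixed by $g$ and lies in $f+L(\xi_f)$. If $g$ were not scalar, this would give $f\in\Sigma+L(\xi_f)$, contrary to the choice of $f$. So $g$ is scalar. As it fixes a non-zero vector of $V/L(\xi_f)$, it belongs to $\mu_d$. \qed

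\subsection{The main theorem.}

\begin{thm}\label{main}
Let $d\geq 12$ be even and let $n\geq 4$ be prime to $d$. Assume that $(d,n)$ is different from $(12,5)$, $(14,5)$, $(16,5)$, and $(14,9)$. Then the moduli space $\mathcal M_{d,n}$ of hypersurfaces of degree $d$ in $\mathbb P^{n-1}$ is rational.
\end{thm}

\proof By Proposition \ref{nonempty}, the invariant open set $U$ is dense in $V$. By Claims \ref{fibres} and \ref{free}, the morphism $\pi:U\to Z$ satisfies conditions $(i)$ and $(ii)$ of Proposition \ref{crit}. \qed

\medskip

Taking $n=d+1$, we obtain the case of Fano hypersurfaces of index one.

\begin{cor}
For every even $d\geq 12$, the moduli space of hypersurfaces of degree $d$ in $\mathbb P^d$ is rational.
\end{cor}

\begin{rem}
{\rm The same proof shows that $\mathcal M_{10,n}$ is rational for $n\equiv 1\pmod{10}$, $n\geq 11$. In this case $\delta=3$, and Claim \ref{deal}$(i)$ with $r=1$ gives a system with overlap at least $4$. The exponent $d-2\delta-3$ equals $1$, and the proof of Lemma \ref{aut} uses only that $d\geq 10$.}
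\end{rem}

\begin{rem}
{\rm The evenness of $d$ is essential for writing $F$ as a sum of squares, and Theorem \ref{main} says nothing about odd degrees. The coprimality is also essential for the method: if $d$ and $n$ have a common divisor greater than one, there is no equivariant rational map from $V$ to $\mathbb P(E)$. The pairs (\ref{exc}) are excluded only because Claim \ref{deal} does not guarantee a sufficient overlap for them.}
\end{rem}

\end{document}
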